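\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\hH}{\widehat{\mathcal H}}
\newcommand{\clB}{\overline{B}}
\newcommand{\bs}{\partial^{\sharp}}
\newcommand{\bo}{\partial^{\circ}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title{Federer's criterion for finite perimeter\\
in arbitrary complete metric measure spaces
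\footnote{{\it Keywords\,}: metric measure space, set of finite perimeter,
Federer's characterization, regular set, non-centered density, Baire category.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Federer's criterion, a set has finite perimeter as soon as its
measure-theoretic boundary has finite codimension one Hausdorff measure.
Lahti proved this in complete metric spaces with a doubling measure and a
$(1,1)$-Poincar\'e inequality. We remove both assumptions: the criterion holds
in every complete metric measure space if densities are tested on regular sets
of finite perimeter rather than on balls. Such a change is unavoidable, and
under Lahti's assumptions it only makes the boundary smaller. Under those
assumptions we also obtain the optimal density threshold: in a geodesic space
it suffices to count the points where the set and its complement both have
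non-centered upper density one. In $\R^n$ this sharpens theorems of Federer
and Chleb\'ik.
\end{abstract}

\section{Introduction}

The perimeter $P(E,\Om)$ of a set $E$ in an open set $\Om$ makes sense in any
metric measure space $(X,d,\mu)$, see \cite{ADM,M}. Its relation to the
boundary of $E$, however, has mostly been studied in \emph{PI spaces}, by which
we mean complete spaces with a doubling measure and a $(1,1)$-Poincar\'e
inequality; the definitions are given in Section \ref{sec:prelim}. The model
result is due to Federer \cite[Section 4.5.11]{Fed}: a set $E\subset\R^n$ has
finite perimeter exactly when its measure-theoretic boundary $\partial^*E$ has
finite $\cH^{n-1}$-measure. Let $\cH$ be the Hausdorff measure of codimension
one. In PI spaces, Ambrosio \cite{A1} proved that a finite perimeter measure is
comparable to the restriction of $\cH$ to $\partial^*E$, and Lahti
\cite[Theorem 1.1]{L} proved \emph{Federer's criterion}
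\begin{equation}\label{eq:Federer}
\cH(\partial^*E\cap\Om)<\infty\quad\Longrightarrow\quad P(E,\Om)<\infty .
\end{equation}

Several refinements have been found since, again in PI spaces. Lahti
\cite{L-new} replaced $\partial^*E$ by the strong boundary, where the lower
densities of $E$ and $X\setminus E$ are at least a small structural constant.
Eriksson-Bique \cite{EB} gave a short proof of \eqref{eq:Federer}, which applies
to the set where both upper densities exceed a small constant; in geodesic
spaces this constant depends only on the doubling constant. A version with a
capacitary boundary appears in \cite{LL}. In $\R^n$, Chleb\'ik \cite{Ch} showed
that it is enough to consider the preponderant boundary, where both upper
densities are at least $1/2$. On the other hand, examples of Lahti and Zhou
\cite{LZ} show that doubling and the Poincar\'e inequality are both essential
for \eqref{eq:Federer}. We will see in Example \ref{ex:weight} that
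\eqref{eq:Federer} fails even for a doubling measure on $\R^2$ that supports a
$(1,p)$-Poincar\'e inequality for every $p>1$.

Our main result shows that these failures come from testing densities on balls.
Let $X$ be any complete metric space, and let $\mu$ be any Borel regular
measure that is positive and finite on balls. The number
\[
N(x,r):=1+\log\frac{\mu(B(x,r))}{\mu(B(x,r/20))}
\]
plays the role of the dimension at the point $x$ and the scale $r$. Fix the
absolute constant $\Lambda:=10^5$.

\begin{definition}\label{def:regular}
A measurable set $G\subset B(x,r)$ is \emph{regular in} $B(x,r)$ if $\mu(G)>0$ and
\[
rP(G,X)\le \Lambda N(x,r)\mu(G).
\]
The boundary $\bs E$ of a measurable set $E$ consists of the points $x$ with
the following property: for every $\eps>0$ there are radii $r,r'<\eps$ and sets
$G,G'$, regular in $B(x,r)$ and $B(x,r')$ respectively, such that
\[
\mu(G\setminus E)<\eps\mu(G)\quad\textrm{and}\quad\mu(G'\cap E)<\eps\mu(G').
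\]
\end{definition}

Thus $x\in\bs E$ if $E$ and $X\setminus E$ both have upper density one at $x$
with respect to regular sets. In $\R^n$, sets that are regular in this sense
are familiar from Pfeffer's work on the Gauss--Green theorem \cite{Pf}. We
denote by $\hH$ the Hausdorff measure constructed from $\mu(B(x,4r))/r$ in
place of $\mu(B(x,r))/r$. It is comparable to $\cH$ when $\mu$ is doubling.

\begin{theorem}\label{thm:main}
Let $X$ be a complete metric space with a Borel regular measure $\mu$ that is
positive and finite on balls. If $\Om\subset X$ is open and $E\subset X$ is
measurable, then
\[
P(E,\Om)=P(E,\bs E\cap\Om)\le\hH(\bs E\cap\Om).
\]
Moreover, if $\bs E\cap\Om$ is $\sigma$-finite with respect to $\hH$, then
\[
P(E,\Om)\le\hH(\bs E\cap\partial^*E\cap\Om).
\]
\end{theorem}

No doubling condition, Poincar\'e or isoperimetric inequality, or local
compactness is assumed, and the perimeter is not assumed to be finite. In a PI
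space we have $\bs E\subset\partial^*E$ (Proposition \ref{prop:PI}), so the
theorem contains \eqref{eq:Federer}. The equality extends to all complete
spaces the part of Ambrosio's theorem which says that the perimeter is
concentrated on the boundary. The last assertion gives the criterion with the
usual boundary $\partial^*E$ in a large class of spaces, see Corollary
\ref{cor:literal}.

In PI spaces the threshold one can be reached with balls alone, provided that
they need not be centered at the point. For $L\ge1$, let $\bo_LE$ be the set of
points $x$ such that for every $\eps>0$ there are balls $B,B'$ of radii less
than $\eps$ with
\begin{equation}\label{eq:def circ}
x\in LB\cap LB',\qquad\mu(B\setminus E)<\eps\mu(B),\qquad\mu(B'\cap E)<\eps\mu(B').
\end{equation}
We write $\bo E:=\bo_1E$. For a doubling measure, $\partial^*E$ is the set
where the non-centered upper densities of $E$ and $X\setminus E$ are both
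positive, whereas $\bo E$ is the set where they are both equal to one. Every PI
space is $L$-quasiconvex for some $L$, and $L=1$ in a geodesic space.

\begin{theorem}\label{thm:PI}
Let $X$ be an $L$-quasiconvex PI space. There is a constant $C$, depending only
on $L$ and the doubling and Poincar\'e constants, such that for every open
$\Om\subset X$ and every measurable $E\subset X$,
\[
C^{-1}\cH(\bo_LE\cap\Om)\le P(E,\Om)\le C\cH(\bo_LE\cap\Om).
\]
\end{theorem}

In Euclidean space we can use the integralgeometric measure $\mathcal I^{n-1}$,
as Federer and Chleb\'ik did. Let $|\cdot|$ denote Lebesgue measure, and let
$B^+_\nu(x,r):=\{y\in B(x,r):\,(y-x)\cdot\nu>0\}$.

\begin{theorem}\label{thm:Euclid}
If $\Om\subset\R^n$, $n\ge2$, is open and $E\subset\R^n$ is measurable, then
\[
P(E,\Om)=\mathcal I^{n-1}(\bo E\cap\Om)=\cH^{n-1}(\bo E\cap\Om).
\]
Here $x\in\bo E$ if and only if
\begin{equation}\label{eq:halfballs}
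\liminf_{r\to0}\min_{|\nu|=1}\frac{|B^+_\nu(x,r)\setminus E|}{r^n}=0
\quad\textrm{and}\quad
\liminf_{r\to0}\min_{|\nu|=1}\frac{|B^+_\nu(x,r)\cap E|}{r^n}=0 .
\end{equation}
\end{theorem}

So one only needs to count the points at which each of $E$ and
$\R^n\setminus E$ fills a half-space along some sequence of scales. These
points lie in the preponderant boundary, and smooth domains show that nothing
larger than a half-space can be required. Theorem \ref{thm:PI} does not contain
the result of \cite{L-new} on lower densities; in fact the two results cannot
be combined, see Remark \ref{rmk:strong}.

The proof of Theorem \ref{thm:main} uses neither the fine topology, as in
\cite{L}, nor the content bounds of \cite{EB}. In Section \ref{sec:regular} we
cover $X\setminus\bs E$ by countably many closed sets that are removable for
the perimeter. This is a statement about zero boundary values in the spirit of
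\cite{KKST,SZ}. The lack of doubling is overcome by a partition of unity that
adapts the ball growing technique of Leighton and Rao \cite{LR}; bounds in
terms of the logarithm of a local growth rate are known for random partitions,
see \cite{FRT}. In Section \ref{sec:proof} we finish with a category argument
of the type used for the Denjoy integral and the Looman--Menchoff theorem
\cite{Saks}. Theorems \ref{thm:PI} and \ref{thm:Euclid} are proved in Section
\ref{sec:balls}. The first builds on the nested ball constructions of
\cite{EB,KoLa,L}, and the second on Federer's analysis of lines. Consequences
and examples are collected in Section \ref{sec:discussion}.

\section{Preliminaries}\label{sec:prelim}

Here we fix the notation and list the known facts that will be used.

We always assume that $(X,d)$ is complete and that $\mu$ is a Borel regular
outer measure with $0<\mu(B)<\infty$ for every ball $B$. Then $X$ is separable.
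Balls $B=B(x,r)$ are open and come with a center and a radius. We write
$tB:=B(x,tr)$, $\clB(x,r):=\{y:\,d(x,y)\le r\}$, and
$A^s:=\{y:\,\dist(y,A)<s\}$. For $A\subset X$, let
\[
\cH(A):=\lim_{R\to0}\,\inf\left\{\sum_i\frac{\mu(B(x_i,r_i))}{r_i}:\,
A\subset\bigcup_iB(x_i,r_i),\ r_i\le R\right\},
\]
with finite or countable coverings. We define $\hH$ in the same way but with
$\mu(B(x_i,4r_i))$ in the numerator. Both are Borel regular outer measures.

For a measurable set $E$, let $O_E$ be the set of points $x$ where
$\mu(E\cap B(x,r))/\mu(B(x,r))\to0$ as $r\to0$. Let $I_E:=O_{X\setminus E}$ and
$\partial^*E:=X\setminus(I_E\cup O_E)$. The quotient is a Borel function of $x$
and is left continuous in $r$, so these are Borel sets.

The slope of a locally Lipschitz function $u$ is
$|\nabla u|(x):=\limsup_{y\to x}|u(y)-u(x)|/d(x,y)$, with value $0$ at isolated
points. Given finitely many balls $B(x_i,r_i)$, the Lipschitz function
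$\zeta:=\min\{1,\min_i(d(\cdot,x_i)/r_i-1)_+\}$ vanishes on their union and satisfies
\begin{equation}\label{eq:cutoff}
0\le1-\zeta\le\sum_i\chi_{\clB(x_i,2r_i)},\qquad
|\nabla\zeta|\le\sum_i\frac{1}{r_i}\chi_{\clB(x_i,2r_i)} .
\end{equation}

Let $u$ be a bounded measurable function on $X$. For a bounded open set $W$, put
\[
\|Du\|(W):=\inf\left\{\liminf_{i\to\infty}\int_W|\nabla u_i|\,d\mu:\,
u_i\textrm{ locally Lipschitz in }W,\ u_i\to u\textrm{ in }L^1(W)\right\}.
\]
For an unbounded open set we take the supremum over its bounded open subsets,
and for an arbitrary set the infimum over the open sets containing it. Then
$\|Du\|$ is a Borel measure with values in $[0,\infty]$; see
\cite[Section 5]{ADM}, which extends \cite[Theorem 3.4]{M} to complete
separable spaces. Using upper gradients instead of slopes, as in \cite{L},
gives the same total variation \cite{ADM}. The perimeter of $E$ is
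$P(E,\cdot):=\|D\chi_E\|$.

The quantity $\|Du\|(W)$ is a seminorm in $u$, and it is lower semicontinuous
in $L^1(W)$. The perimeter is countably subadditive with respect to unions of
sets. If $u,v$ are locally Lipschitz with values in $[0,1]$, then
$|\nabla(uv)|+|\nabla(u(1-v))|\le|\nabla u|+2|\nabla v|$. Hence for all
measurable $E$ and $U$,
\begin{equation}\label{eq:split}
P(E\setminus U,\cdot)+P(E\cup U,\cdot)\le P(U,\cdot)+2P(E,\cdot).
\end{equation}
If $u\ge0$ has bounded support, we have the coarea formula
\begin{equation}\label{eq:coarea}
\|Du\|(X)=\int_0^\infty P(\{u>t\},X)\,dt,
\end{equation}
see \cite[Proposition 4.2]{M}, and \cite[Section 4]{ADG} for general spaces.
Finally, let $\varphi\ge0$ be bounded and Lipschitz, and let $V\subset W$ be
open sets with $W\cap\spt\varphi\subset V$ and $\|Du\|(V)<\infty$. Then
\begin{equation}\label{eq:Leibniz}
\|D(\varphi u)\|(W)\le\int_V\varphi\,d\|Du\|+\int_W|u||\nabla\varphi|\,d\mu .
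\end{equation}
To see this, we may take $W$ bounded. If $(u_i)$ is an optimal sequence in $V$,
then $|\nabla u_i|\,\mu\to\|Du\|$ weakly in $V$ by the portmanteau theorem, and
the functions $\varphi u_i$, extended by zero, give \eqref{eq:Leibniz}.

We call $X$ a \emph{PI space} if there are constants $C_d,C_P,\lambda\ge1$ such
that for every ball $B$ of radius $r$ we have $\mu(2B)\le C_d\mu(B)$ and
\[
\int_B|u-u_B|\,d\mu\le C_Pr\int_{\lambda B}g\,d\mu
\]
whenever $u$ is locally integrable and $g$ is an upper gradient of $u$. Here
$u_B$ is the mean value of $u$ in $B$. We only use this for locally Lipschitz
$u$ and $g=|\nabla u|$. PI spaces are proper. They are also $L$-quasiconvex for
some $L$, that is, any $x,y$ can be joined by a curve of length at most
$Ld(x,y)$. In a geodesic PI space one can take $\lambda=1$ after changing
$C_P$. For these facts see \cite[Chapters 3 and 4]{BB}. Write
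\[
\omega(E,B):=\min\{\mu(B\cap E),\mu(B\setminus E)\}.
\]
Since $\omega(E,B)\le\int_B|\chi_E-c|\,d\mu$ for every constant $c$, in a PI space we have
\begin{equation}\label{eq:isop}
\omega(E,B)\le C_PrP(E,\lambda B).
\end{equation}
By \cite[Theorem 5.3]{A1}, in a PI space there is also
$\alpha=\alpha(C_d,C_P,\lambda)>0$ such that
\begin{equation}\label{eq:Ambrosio}
\alpha\cH(\partial^*E\cap\Om)\le P(E,\Om).
\end{equation}

\emph{The doubling condition and the Poincar\'e inequality are assumed only
where we explicitly say so.}

\section{Regular sets and removability}\label{sec:regular}

In this section $E\subset X$ is a measurable set. For $\eps>0$, let $A_\eps(E)$
be the set of points $x$ such that $\mu(G\setminus E)\ge\eps\mu(G)$ whenever
$0<r<\eps$ and $G$ is regular in $B(x,r)$. By Definition \ref{def:regular},
\begin{equation}\label{eq:complement}
X\setminus\bs E=\bigcup_{k=1}^\infty\big(A_{1/k}(E)\cup A_{1/k}(X\setminus E)\big).
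\end{equation}
Our goal is to show that the closure of $A_\eps(E)$ has the following property.

\begin{definition}
A closed set $K\subset X$ is \emph{removable for} $E$ if $P(F,W\cap K)=0$
whenever $F\subset E$ is measurable, $W$ is open, and $P(F,W\setminus K)<\infty$.
\end{definition}

We begin with a substitute for the partitions of unity of doubling spaces.

\begin{lemma}\label{lem:partition}
Let $A\subset X$ and $s>0$, and let $m$ be a finite nonzero Borel measure
concentrated on $A^s$. Then there are points $z_1,\dots,z_p\in A$ and Lipschitz
functions $\varphi_1,\dots,\varphi_p\ge0$ such that $\varphi_k=0$ outside
$B(z_k,20s)$, $\sum_k\varphi_k\le1$, and
\[
\sum_{k=1}^p\int_X\varphi_k\,dm\ge\frac{m(X)}2,\qquad
\sum_{k=1}^p\frac1{N(z_k,20s)}\int_X|\nabla\varphi_k|\,dm\le\frac4s\,m(X).
\]
\end{lemma}
\begin{proof}
Let $\{x_i\}$ be a maximal subset of $A$ with mutual distances at least $2s$.
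The balls $B(x_i,3s)$ cover $A^s$. Choose a finite set of indices $I$ such that
$Q:=\bigcup_{i\in I}B(x_i,3s)$ satisfies $m(X\setminus Q)\le m(X)/4$. Put
\[
D_i:=\frac{\mu(B(x_i,20s))}{\mu(B(x_i,s))},\qquad N_i:=N(x_i,20s)=1+\log D_i .
\]
If $y\in\clB(x_i,6s)$, then $B(x_i,s)\subset B(y,7s)\subset B(x_i,20s)$. As the
balls $B(x_i,s)$ are disjoint, it follows that
\begin{equation}\label{eq:overlap}
\sum_{i\in I}D_i^{-1}\chi_{\clB(x_i,6s)}\le1 .
\end{equation}

\subparagraph{Step 1.}
Let $\nu\le m$ be a measure with $\nu(X)>m(X)/2$. We claim that there are
$i\in I$ with $\nu(B(x_i,3s))>0$ and a Lipschitz function
$\eta\colon X\to[0,1]$, equal to $1$ on $B(x_i,3s)$ and supported in
$\clB(x_i,6s)$, such that
\begin{equation}\label{eq:one ball}
\int_X|\nabla\eta|\,d\nu\le\frac{2N_i}s\int_X\eta\,d\nu .
\end{equation}
Indeed, $\nu(Q)>\nu(X)/2$, and so by \eqref{eq:overlap},
\[
\sum_{i\in I}D_i^{-1}\nu(\clB(x_i,6s))\le\nu(X)<2\sum_{i\in I}\nu(B(x_i,3s)).
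\]
Hence $\nu(\clB(x_i,6s))<2D_i\,\nu(B(x_i,3s))$ for some $i\in I$. Let
$q:=\lceil N_i\rceil\le2N_i$ and $t_l:=3s(1+l/q)$. Since $2D_i\le e^q$, there is
$l\in\{0,\dots,q-1\}$ with $\nu(\clB(x_i,t_{l+1}))\le e\,\nu(\clB(x_i,t_l))$. Let
$\eta$ be the $q/(3s)$-Lipschitz radial cutoff that equals $1$ on
$\clB(x_i,t_l)$ and $0$ outside $B(x_i,t_{l+1})$. Then
\[
\int_X|\nabla\eta|\,d\nu\le\frac q{3s}\nu(\clB(x_i,t_{l+1}))
\le\frac{2eN_i}{3s}\int_X\eta\,d\nu,
\]
which gives \eqref{eq:one ball}.

\subparagraph{Step 2.}
Let $\psi_0:=1$. As long as $\int_X\psi_{k-1}\,dm>m(X)/2$, apply Step 1 to
$\nu=\psi_{k-1}m$ to obtain $i_k$ and $\eta_k$, and put
\[
\varphi_k:=\eta_k\psi_{k-1},\qquad\psi_k:=(1-\eta_k)\psi_{k-1}.
\]
Since $\psi_k=0$ on $B(x_{i_k},3s)$, no index is chosen twice. So the process
stops after some number $p$ of steps. Then $\sum_k\varphi_k=1-\psi_p\le1$ and
$\sum_k\int_X\varphi_k\,dm\ge m(X)/2$. Among the points $x_i$, $i\in I$, with
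$d(x_i,x_{i_k})\le12s$, let $z_k$ be one for which $N_i$ is largest. Then
$\varphi_k=0$ outside $\clB(z_k,18s)$.

By the product rule,
\[
|\nabla\varphi_k|\le\sum_{l\le k}c_{kl}\,\psi_{l-1}|\nabla\eta_l|,
\qquad c_{kk}:=1,\quad c_{kl}:=\eta_k\prod_{l<j<k}(1-\eta_j)\ \textrm{ for }l<k,
\]
and $\sum_{k\ge l}c_{kl}\le2$ for each $l$. If the term with indices $k,l$ is
nonzero at some point, then this point lies in
$\clB(x_{i_k},6s)\cap\clB(x_{i_l},6s)$, and so $N(z_k,20s)\ge N_{i_l}$.
Therefore, by \eqref{eq:one ball},
\[
\sum_k\frac1{N(z_k,20s)}\int_X|\nabla\varphi_k|\,dm
\le2\sum_l\frac1{N_{i_l}}\int_X|\nabla\eta_l|\,\psi_{l-1}\,dm
\le\frac4s\sum_l\int_X\varphi_l\,dm\le\frac4s\,m(X).\qedhere
\]
\end{proof}

Near $A_\eps(E)$ we now obtain an inequality of Poincar\'e type, although the
space need not support any. It is important that the constant in front of the
variation is small.

\begin{proposition}\label{prop:Poincare}
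Let $A:=A_\eps(E)$ and $0<s<\eps/20$. If $u\ge0$ is a bounded measurable
function with bounded support that vanishes outside $A^s$, then
\[
\int_Xu\,d\mu\le\frac s{1000}\|Du\|(X)+\frac4\eps\int_{X\setminus E}u\,d\mu .
\]
\end{proposition}
\begin{proof}
We can assume that $\|Du\|(X)<\infty$ and $\int_Xu\,d\mu>0$. If $z\in A$, then
every measurable $G\subset B(z,20s)$ satisfies
\[
\mu(G)\le\frac{20s}{\Lambda N(z,20s)}P(G,X)+\frac1\eps\mu(G\setminus E);
\]
the second term suffices if $G$ is regular in $B(z,20s)$, and the first if it
is not. Take $z_k$ and $\varphi_k$ from Lemma \ref{lem:partition} with
$m=u\mu$. Apply the above inequality to $G=\{\varphi_ku>t\}$ and integrate over
$t>0$. By \eqref{eq:coarea} and \eqref{eq:Leibniz},
\[
\int_X\varphi_ku\,d\mu\le\frac{20s}{\Lambda N(z_k,20s)}
\left(\int_X\varphi_k\,d\|Du\|+\int_X|\nabla\varphi_k|u\,d\mu\right)
+\frac1\eps\int_{X\setminus E}\varphi_ku\,d\mu .
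\]
Summing over $k$ and using $N\ge1$, we get
\[
\frac12\int_Xu\,d\mu\le\frac{20s}\Lambda\|Du\|(X)+\frac{80}\Lambda\int_Xu\,d\mu
+\frac1\eps\int_{X\setminus E}u\,d\mu .
\]
As $80/\Lambda<1/1000$, we can absorb the middle term and multiply by $4$.
\end{proof}

Removability will be checked with cutoff functions.

\begin{lemma}\label{lem:cutoff}
Let $K$ be closed, let $B$ be a ball, and let $P(F,B\setminus K)<\infty$.
Suppose that there are Lipschitz functions $\zeta_l\colon X\to[0,1]$, each
vanishing in a neighborhood of $K$, such that
\[
\int_{F\cap B}(1-\zeta_l+|\nabla\zeta_l|)\,d\mu\to0 .
\]
Then $P(F,B\cap K)=0$.
\end{lemma}
\begin{proof}
We have $\zeta_l\chi_F\to\chi_F$ in $L^1(B)$. Lower semicontinuity and
\eqref{eq:Leibniz} give $P(F,B)\le P(F,B\setminus K)<\infty$.
\end{proof}

\begin{theorem}\label{thm:removable}
For every $\eps>0$, the closure of $A_\eps(E)$ is removable for $E$.
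\end{theorem}
\begin{proof}
Let $A:=A_\eps(E)$, which we can assume to be nonempty. Let $K:=\overline A$ and
$\delta:=\dist(\cdot,K)$, so that $A^s=\{\delta<s\}$.

\subparagraph{Step 1.}
We show that $\mu(E\cap K)=0$. Let $H\subset E\cap K$ be nonempty, closed and
bounded. Proposition \ref{prop:Poincare} with $u=(1-\dist(\cdot,H)/s)_+$ gives
\[
\mu(H)\le\frac{\mu(H^{2s})}{1000}+\frac4\eps\mu(H^s\setminus H).
\]
Letting $s\to0$, we get $\mu(H)=0$. The claim follows by inner regularity.

\subparagraph{Step 2.}
Let $F\subset E$ be measurable and let $W$ be open with
$P(F,W\setminus K)<\infty$. By separability it suffices to prove that
$P(F,B\cap K)=0$ for each ball $B=B(x,R)$ with $2B\subset W$. Put
\begin{gather*}
L_j(t):=\clB(x,t)\cap\{2^{-j-1}\le\delta\le2^{-j}\},\qquad
b_j(t):=2^j\mu(F\cap L_j(t)),\\
p_j:=P(F,W\cap\{0<\delta<2^{-j+1}\}).
\end{gather*}
Since $P(F,W\setminus K)<\infty$, the numbers $p_j$ decrease to $0$. We claim that
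\begin{equation}\label{eq:recursion}
b_j(t)\le p_j+\frac1{16}\max_{|i-j|\le1}b_i(t+2^{-j})
\end{equation}
whenever $2^{-j+1}<\eps/20$ and $t+2^{-j}<2R$. We can assume that
$L_j(t)\ne\emptyset$. The function
$\varphi:=(1-2^{j+2}\dist(\cdot,L_j(t)))_+$ is supported in
\[
\clB(x,t+2^{-j})\cap\{2^{-j-2}\le\delta<2^{-j+1}\}
\subset\bigcup_{|i-j|\le1}L_i(t+2^{-j})\subset W\setminus K .
\]
Apply Proposition \ref{prop:Poincare} with $s=2^{-j+1}$ to $u=\varphi\chi_F$,
which vanishes outside $E$. By \eqref{eq:Leibniz},
\[
b_j(t)\le\frac{\|D(\varphi\chi_F)\|(X)}{500}
\le\frac1{500}\Big(p_j+\sum_{|i-j|\le1}2^{j+2-i}\,b_i(t+2^{-j})\Big).
\]
This proves \eqref{eq:recursion}, because $(8+4+2)/500<1/16$.

\subparagraph{Step 3.}
Let $l\in\N$ be large, and apply \eqref{eq:recursion} $l$ times, starting from
$j=2l$ and $t=R$. All the indices that occur lie between $l$ and $3l$, and all
the radii are at most $R+l2^{-l}<2R$. Thus
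\[
b_{2l}(R)\le2p_l+16^{-l}\,2^{3l}\mu(2B)\to0\quad\textrm{as }l\to\infty .
\]
The functions $\zeta_l:=\min\{1,(2^{2l+1}\delta-1)_+\}$ vanish near $K$, and
$\int_{F\cap B}|\nabla\zeta_l|\,d\mu\le2b_{2l}(R)$. By Step 1, $\zeta_l\to1$
almost everywhere in $F$. Lemma \ref{lem:cutoff} completes the proof.
\end{proof}

For the last assertion of Theorem \ref{thm:main} we need a second, simpler
class of removable sets.

\begin{lemma}\label{lem:finite}
Let $K$ be compact with $\hH(K)<\infty$, and suppose that
\[
\theta(\tau):=\sup_{x\in K,\ 0<r\le\tau}\frac{\mu(E\cap B(x,r))}{\mu(B(x,r))}\to0
\quad\textrm{as }\tau\to0 .
\]
Then $K$ is removable for $E$.
\end{lemma}
\begin{proof}
Given $0<\tau<1$, cover $K$ by finitely many balls $B_i=B(x_i,r_i)$, each
containing a point $y_i\in K$, such that $r_i\le\tau$ and
$\sum_i\mu(4B_i)/r_i\le\hH(K)+1$. We have
$\clB(x_i,2r_i)\subset B(y_i,3r_i)\subset4B_i$. So the function $\zeta$ from
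\eqref{eq:cutoff} satisfies
\[
\int_E(1-\zeta+|\nabla\zeta|)\,d\mu\le2\sum_i\frac{\mu(E\cap B(y_i,3r_i))}{r_i}
\le2\theta(3\tau)(\hH(K)+1).
\]
Let $\tau\to0$ and use Lemma \ref{lem:cutoff}.
\end{proof}

\section{Proof of the criterion}\label{sec:proof}

A countable union of removable sets may well be dense, so we cannot remove the
sets one after another. This is where completeness enters.

\begin{proposition}\label{prop:Baire}
Let $E$ be measurable, and let $U\subset X$ and $W\subset\Om\subset X$ be open.
Suppose that $\Om\setminus(U\cup W)$ is covered by countably many closed sets
$K_j$, each of which is removable for $E$ or for $X\setminus E$. Then
\[
P(E\setminus U,\Om)+P(E\cup U,\Om)\le P(U,\Om)+2P(E,W).
\]
\end{proposition}
\begin{proof}
We can assume that the right-hand side is finite. Let $F_1:=E\setminus U$ and
$F_2:=X\setminus(E\cup U)$. Call an open set $V\subset\Om$ admissible if
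\begin{equation}\label{eq:admissible}
P(F_1,H)+P(F_2,H)\le P(U,H)+2P(E,H\cap W)
\end{equation}
for every Borel set $H\subset V$. The set $W$ is admissible by
\eqref{eq:split}, and $U\cap\Om$ is admissible since it meets neither $F_1$ nor
$F_2$. By separability, the union $V$ of all admissible sets is admissible. We
have to show that $V=\Om$.

Suppose that $K:=\Om\setminus V$ is nonempty. It is a relatively open subset of
the complete space $X\setminus V$, and it is covered by the sets $K_j$. By
Baire's theorem there are a ball $B\subset\Om$ and an index $j$ with
\[
\emptyset\ne K\cap B\subset K_j .
\]
By symmetry we can assume that $K_j$ is removable for $E$. Since
$B\setminus K_j\subset V$, inequality \eqref{eq:admissible} holds for Borel
sets $H\subset B\setminus K_j$. In particular $P(F_1,B\setminus K_j)<\infty$,
and so $P(F_1,B\cap K_j)=0$. As $\chi_{F_2}=1-\chi_U-\chi_{F_1}$, for Borel
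sets $H\subset B\cap K_j$ we get
\[
P(F_1,H)+P(F_2,H)\le P(U,H)+2P(F_1,H)=P(U,H).
\]
Thus $B$ is admissible, which contradicts $K\cap B\ne\emptyset$.
\end{proof}

The three assertions of the main theorem are special cases of the following one.

\begin{theorem}\label{thm:general}
Let $E$ be measurable and let $W\subset\Om$ be open sets. If
$(\bs E\cap\Om)\setminus W$ is $\sigma$-finite with respect to $\hH$, then
\[
P(E,\Om)\le P(E,W)+\tfrac12\,\hH\big((\bs E\cap\partial^*E\cap\Om)\setminus W\big).
\]
\end{theorem}
\begin{proof}
We can assume that $\Om$ is bounded and that the right-hand side is finite.
Remove from $\Om\setminus W$ the closures of all the sets $A_{1/k}(E)$ and
$A_{1/k}(X\setminus E)$, and call the remaining Borel set $T$. By
\eqref{eq:complement} we have $T\subset\bs E$, so $T$ is a countable union of
Borel sets of finite $\hH$-measure. Finite Borel measures on $X$ are inner
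regular with respect to compact sets. Together with Egorov's theorem, this
shows that $\hH$-almost all of $T\cap O_E$ is covered by countably many compact
sets as in Lemma \ref{lem:finite}. The same holds for $T\cap I_E$, with
$X\setminus E$ in place of $E$. In view of Theorem \ref{thm:removable}, there
is therefore a set $S$, the union of $T\cap\partial^*E$ and an $\hH$-null set,
such that $\Om\setminus(S\cup W)$ is covered by countably many closed sets,
each removable for $E$ or for $X\setminus E$.

Let $\tau>0$, and cover $S$ by balls $B_i=B(x_i,r_i)$ with $r_i\le\tau$ and
$\sum_i\mu(4B_i)/r_i\le\hH(S)+\tau$. Applying \eqref{eq:coarea} to
$\min\{1,(2-d(\cdot,x_i)/r_i)_+\}$, we find $t_i\in(1,2)$ with
$P(t_iB_i,X)\le\mu(4B_i)/r_i$. The open set $U_\tau:=\bigcup_it_iB_i$ contains $S$, and
\[
P(U_\tau,X)\le\hH(S)+\tau,\qquad\mu(U_\tau)\le\tau(\hH(S)+\tau).
\]
Apply Proposition \ref{prop:Baire} with $U=U_\tau$ and let $\tau\to0$. By lower
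semicontinuity, $2P(E,\Om)\le\hH(S)+2P(E,W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:general} with $W=\emptyset$ gives the last assertion, and
hence also $P(E,\Om)\le\hH(\bs E\cap\Om)$. If $W$ is open and
$\bs E\cap\Om\subset W\subset\Om$, the same theorem gives $P(E,\Om)\le P(E,W)$.
Taking the infimum over $W$, we obtain $P(E,\Om)=P(E,\bs E\cap\Om)$.
\end{proof}

\section{Proof of the characterizations}\label{sec:balls}

We turn to Theorems \ref{thm:PI} and \ref{thm:Euclid}. By \eqref{eq:def circ},
$\bo_LE$ is a $G_\delta$ set, and it is contained in $\partial^*E$ when $\mu$
is doubling. In the next two results $X$ is a geodesic PI space and
$\lambda=1$. Spheres in $X$ are porous, as one sees by moving along a geodesic
toward the center, and so they have measure zero. Consequently
$y\mapsto\mu(H\cap B(y,\rho))$ is continuous for every measurable $H$ and every
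$\rho>0$. For a ball $B$ of radius $r$ we write $h(B):=\mu(B)/r$.

\begin{lemma}\label{lem:open}
Let $O\subset X$ be open and let $B=B(x,r)$. If $\partial O\cap\clB(x,r)$ is
covered by balls $B_i$ of radii at most $4r$, then
$\omega(O,B)\le C_1r\sum_ih(B_i)$, where $C_1=C_1(C_d,C_P)$.
\end{lemma}
\begin{proof}
By compactness we can assume that the covering is finite. With $\zeta$ as in
\eqref{eq:cutoff}, the function $v:=\zeta\chi_O$ is locally Lipschitz in a
neighborhood of $\clB(x,r)$, and $|\nabla v|\le|\nabla\zeta|$ there. Hence
\[
\omega(O,B)\le\int_B|\chi_O-v_B|\,d\mu
\le\int_B(1-\zeta)\,d\mu+C_Pr\int_B|\nabla\zeta|\,d\mu ,
\]
and the result follows from \eqref{eq:cutoff} and doubling.
\end{proof}

\begin{proposition}\label{prop:strong}
For every measurable $E$ and every ball $B$ of radius $r$,
\[
\omega(E,B)\le C_0r\,\cH(\bo E\cap B),\qquad C_0:=C_1C_d .
\]
\end{proposition}
\begin{proof}
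Fix an at most countable family of balls $B_i=B(x_i,r_i)$ with
$\sum_ih(B_i)<\infty$. For a ball $B$, let $\Phi(B)$ be the sum of $h(B_i)$
over those $B_i$ that meet $B$. We call a ball $B$ of radius $r$ \emph{good} if
every $B_i$ meeting $B$ has $r_i\le r$, and $\omega(E,B)>C_0r\,\Phi(B)$.

\paragraph{Claim.}
Let $B=B(x,r)$ be good and let $0<\eps\le1/2$. Then there is a good ball $B'$
of radius less than $\eps$, with closure in $B$, such that
$\mu(B'\setminus E)=\eps\mu(B')$.

\paragraph{Proof of claim.}
Suppose not. Choose $r_0\in(r/2,r)$ with
\begin{equation}\label{eq:r0}
\omega(E,B(x,r_0))>C_0r\,\Phi(B).
\end{equation}
For $0<\rho<\min\{\eps,r-r_0\}$, consider the continuous function and the open set
\[
u_\rho(y):=\frac{\mu(B(y,\rho)\setminus E)}{\mu(B(y,\rho))},\qquad
V_\rho:=\{u_\rho<\eps\}.
\]
By Lebesgue's differentiation theorem, $\chi_{V_\rho}\to\chi_E$ almost
everywhere as $\rho\to0$. Let
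\[
T_\rho:=\big(\partial V_\rho\cap\clB(x,r_0)\big)\setminus
\bigcup_{B_i\cap B\ne\emptyset}2B_i .
\]
If $y\in T_\rho$, then $u_\rho(y)=\eps$ and $\clB(y,\rho)\subset B$. Moreover,
if $B_i$ meets $B(y,\rho)$, then $2r_i\le d(y,x_i)<r_i+\rho$, so that
$r_i<\rho$. Since $B(y,\rho)$ is not good, we must have
\[
\eps\,h(B(y,\rho))\le C_0\Phi(B(y,\rho)).
\]
Let $\{y_j\}$ be a maximal $\rho$-separated subset of $T_\rho$. The balls
$B(y_j,\rho)$ cover $T_\rho$, and a ball of radius less than $\rho$ meets at
most $M=M(C_d)$ of them. Thus
\[
\sum_jh(B(y_j,\rho))\le\frac{C_0M}\eps\sum_{r_i<\rho}h(B_i)\to0
\quad\textrm{as }\rho\to0 .
\]
By Lemma \ref{lem:open},
\[
\omega(V_\rho,B(x,r_0))\le C_1r\Big(C_d\Phi(B)+\sum_jh(B(y_j,\rho))\Big).
\]
Letting $\rho\to0$ contradicts \eqref{eq:r0}, and the claim is proved.

\medskip
Goodness is symmetric in $E$ and $X\setminus E$. Starting from a good ball $B$,
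apply the claim alternately to $E$ and to $X\setminus E$, with $\eps\to0$. We
get nested good balls whose radii tend to zero, and by completeness they have a
common point. This point belongs to $\bo E\cap B$. It belongs to no $B_i$,
since $B_i$ does not meet good balls of radius less than $r_i$.

Now let $B$ be any ball, of radius $r$, and suppose that the balls $B_i$ cover
$\bo E\cap B$ and have radii at most $r$. By the above, $B$ is not good. Hence
$\omega(E,B)\le C_0r\sum_ih(B_i)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PI}]
The first inequality follows from \eqref{eq:Ambrosio}. For the second, assume
first that $X$ is geodesic. We use a standard discrete convolution. Given
$t>0$, let $\{y_j\}$ be a maximal $t$-separated subset of $X$, let
$B_j:=B(y_j,t)$, and let $\{\phi_j\}$ be a partition of unity by
$C/t$-Lipschitz functions with $\phi_j=0$ outside $2B_j$. The functions
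$v_t:=\sum_j(\chi_E)_{B_j}\phi_j$ converge boundedly to $\chi_E$ almost
everywhere as $t\to0$. If $2B_k$ meets $B_j$, then $B_k\subset4B_j$, and so
$|(\chi_E)_{B_k}-(\chi_E)_{B_j}|\le C\omega(E,4B_j)/\mu(B_j)$. By Proposition
\ref{prop:strong},
\[
\int_{B_j}|\nabla v_t|\,d\mu\le\frac Ct\,\omega(E,4B_j)\le C\cH(\bo E\cap4B_j).
\]
Let $\Om'$ be an open set with compact closure in $\Om$, and sum over the balls
$B_j$ that meet $\Om'$. The balls $4B_j$ have bounded overlap, and they lie in
$\Om$ when $t$ is small. Thus $P(E,\Om')\le C\cH(\bo E\cap\Om)$, and we let
$\Om'$ increase to $\Om$.

In general, the length metric $d'$ satisfies $d\le d'\le Ld$, and $(X,d',\mu)$
is a geodesic PI space. Passing to $d'$ changes the perimeter and $\cH$ at most
by constant factors. Since $B_d(y,r/L)\subset B_{d'}(y,r)\subset B_d(y,r)$ and
these balls have comparable measures, the set $\bo E$ defined by $d'$ is
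contained in the set $\bo_LE$ defined by $d$. This completes the proof.
\end{proof}

For a Borel set $H\subset\R^n$, the integralgeometric measure is
\[
\mathcal I^{n-1}(H):=c_n\int_{S^{n-1}}\int_{e^\perp}\#\big(H\cap(z+\R e)\big)\,dz\,de,
\qquad c_n^{-1}:=\int_{S^{n-1}}|e_1|\,de .
\]
It is bounded by a constant multiple of $\cH^{n-1}$, and it agrees with
$\cH^{n-1}$ on rectifiable sets \cite[2.10.15, 3.2.26]{Fed}. If the integrand
is replaced by the one-dimensional perimeter of $E\cap(z+\R e)$ in
$\Om\cap(z+\R e)$, the same expression equals $P(E,\Om)$; this follows from
\cite[Theorem 3.103]{AFP}.

\begin{proof}[Proof of Theorem \ref{thm:Euclid}]
We can assume that $E$ is a Borel set. Let $K_k(E)$ be the set of points $x$
such that $|B\setminus E|\ge|B|/k$ for every ball $B\ni x$ of radius less than
$1/k$. This set is closed, and $|E\cap K_k(E)|=0$ by the density theorem. The
sets $K_k(E)$ and $K_k(\R^n\setminus E)$, $k\in\N$, cover $\R^n\setminus\bo E$.
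Fix a direction, which we take to be vertical, and write points as
$(z,t)\in\R^{n-1}\times\R$.

\subparagraph{Step 1.}
We show that on almost every vertical line, no interval of positive length that
lies almost everywhere in $E$ has an endpoint in $K:=K_k(E)$. By symmetry we
consider upper endpoints. For rational numbers $a<b$, let
$f(z):=\inf\{t\ge b:\,(z,t)\in K\}$, which is lower semicontinuous, and let
\[
T:=\{z:\,f(z)<\infty\textrm{ and }(z,t)\in E\textrm{ for a.e. }t\in(a,f(z))\}.
\]
Every exceptional line passes over one of these countably many Borel sets $T$.
Suppose that $T$ has positive measure, and let $z_0\in T$ be a density point of
$T$. Write $B_t:=B((z_0,t),\rho)$, where $\rho<\min\{1/k,(b-a)/2\}$ is so small that
\[
|B_t\setminus(T\times\R)|<|B_t|/k\quad\textrm{for all }t .
\]
Let $\Gamma\subset K$ be the graph of $f|_T$. The set of $t$ for which $B_t$
meets $\Gamma$ is open and nonempty, and its infimum $t_0$ is at least
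$b-\rho$. The balls $B_t$ with $t\le t_0$ miss $\Gamma$. So every
$(z,t)\in B_{t_0}$ with $z\in T$ satisfies $a<t<f(z)$, and hence
$|B_{t_0}\setminus E|<|B_{t_0}|/k$. By continuity the same inequality holds for
some ball $B_t$ that meets $\Gamma$. This contradicts the definition of $K$.

\subparagraph{Step 2.}
For almost every vertical line $\ell$, the conclusion of Step 1 holds for all
$k$, the sets $\ell\cap E\cap K_k(E)$ have length zero, and the same is true
with $\R^n\setminus E$ in place of $E$. Let $J$ be an open interval in such a
line, disjoint from $\bo E$. Let $Q$ be the relatively closed set of points of
$J$ that have no neighborhood in $J$ on which $\chi_E$ is a.e.\ constant.
Suppose that $Q\ne\emptyset$. By Baire's theorem and symmetry, we can assume
that $\emptyset\ne Q\cap J'\subset K_k(E)$ for some $k$ and some open interval
$J'\subset J$. On each component of $J'\setminus Q$ the function $\chi_E$ is
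a.e.\ constant. The component has an endpoint in $K_k(E)$, so the constant is
$0$. Also $\chi_E=0$ a.e.\ in $Q\cap J'$. Thus $\chi_E=0$ a.e.\ in $J'$, a
contradiction. We conclude that $\chi_E$ is a.e.\ constant in $J$.

Therefore the perimeter of $E\cap\ell$ in $\Om\cap\ell$ is at most
$\#(\bo E\cap\Om\cap\ell)$. Integrating over lines and directions, we get
$P(E,\Om)\le\mathcal I^{n-1}(\bo E\cap\Om)$. If $P(E,\Om)=\infty$, all three
quantities in the theorem are thus infinite. Otherwise $\partial^*E\cap\Om$ is
rectifiable and has $\cH^{n-1}$-measure $P(E,\Om)$, see
\cite[Theorems 3.59 and 3.61]{AFP}. Then
$\mathcal I^{n-1}(\bo E\cap\Om)=\cH^{n-1}(\bo E\cap\Om)\le P(E,\Om)$.

\subparagraph{Step 3.}
It remains to verify \eqref{eq:halfballs}. Suppose that $x$ lies in a ball $B$
of radius $\rho$ with $|B\setminus E|<\eps|B|$. Then
$B\supset B(x+\rho\nu/2,\rho/2)$ for some unit vector $\nu$. With
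$r:=\eps^{1/(2n)}\rho$ we get
\[
r^{-n}|B^+_\nu(x,r)\setminus E|\le C(n)\big(r/\rho+\eps\rho^n/r^n\big)
=C(n)\big(\eps^{1/(2n)}+\eps^{1/2}\big).
\]
Conversely, $B_\nu^+(x,r)$ contains the ball $B(x+r\nu/2,r/2)$, and every
slightly larger concentric ball contains $x$. The same applies to the
complement of $E$.
\end{proof}

\section{Some consequences and discussion}\label{sec:discussion}

We first compare $\bs E$ with $\partial^*E$. Let $Z$ be the set of points $x$
for which there are radii $r_j\to0$ and sets $G_j$, regular in $B(x,r_j)$, with
$\mu(G_j)/\mu(B(x,r_j))\to0$. This set depends only on the space. Directly from
the definitions,
\[
\bs E\subset\partial^*E\cup Z\quad\textrm{for every measurable }E .
\]
Hence Theorem \ref{thm:general} has the following consequence.

\begin{corollary}\label{cor:literal}
Let $\Om$ be open, and suppose that $Z\cap\Om$ is $\sigma$-finite with respect
to $\hH$. Then for every measurable set $E$,
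\[
P(E,\Om)=P(E,\partial^*E\cap\Om)\le\hH(\partial^*E\cap\Om).
\]
\end{corollary}

The hypothesis is pointwise and qualitative, and it requires nothing on an
exceptional set of $\sigma$-finite measure. The next proposition shows that the
corollary contains \cite[Theorem 1.1]{L}.

\begin{proposition}\label{prop:PI}
In a PI space $Z=\emptyset$, and so $\bs E\subset\partial^*E$.
\end{proposition}
\begin{proof}
We have $N(x,r)\le N_0:=1+5\log C_d$. Let $G$ be regular in $B(x,r)$ and let
$0<\tau<1$. Cover $B(x,r)$ by balls $B_j$ of radius $\tau r$, centered in
$B(x,r)$, such that the balls $\lambda B_j$ have overlap at most
$M=M(C_d,\lambda)$. If $\mu(G\cap B_j)\le\mu(B_j)/2$ for all $j$, then by
\eqref{eq:isop},
\[
\mu(G)\le C_PM\tau rP(G,X)\le C_PM\Lambda N_0\tau\,\mu(G).
\]
This is impossible for $\tau:=(2C_PM\Lambda N_0)^{-1}$. So for some $j$ we have
$\mu(G)\ge\mu(B_j)/2\ge c\mu(B(x,r))$, where $c=c(C_d,C_P,\lambda)>0$.
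\end{proof}

In general, $\bs E$ cannot be replaced by $\partial^*E$ in Theorem
\ref{thm:main}, even under assumptions very close to those of \cite{L}.

\begin{example}\label{ex:weight}
We construct a doubling measure on $\R^2$ that supports a $(1,p)$-Poincar\'e
inequality for every $p>1$, and an open set $E$ with $\cH(\partial^*E)=0$ and
$P(E,B(0,1))=\infty$. Write $z=(x,y)$, and let
\begin{gather*}
g(x):=\min\{|x|^{5/4},|x|\},\qquad E:=\{z:\,x>0,\ 0<y<g(x)\},\\
v(z):=|y|^{-1/2}+|y-g(x)|^{-1/2},\qquad
w(z):=\frac{|z|^{-3/2}}{\log(e+v(z))},\qquad d\mu:=w\,dz .
\end{gather*}
Both $|z|^{-3/2}$ and $v$ are Muckenhoupt $A_1$ weights, the latter because
$(x,y)\mapsto(x,y-g(x))$ is bi-Lipschitz. For each $q>0$, the function
$(\log(e+t))^q$, $t\ge0$, is comparable to a positive, increasing, concave
function. By Jensen's inequality, $(\log(e+v))^q\in A_1$. So for every $p>1$ we
have $w=w_1w_2^{1-p}$ with $w_1,w_2\in A_1$, and therefore $w\in A_p$. This
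implies doubling and the $(1,p)$-Poincar\'e inequality, see
\cite[Chapter 15]{HKM}.

The set $\partial E\setminus\{0\}$ has locally finite length, and $w$ tends to
zero locally uniformly as we approach it. Hence
$\cH(\partial E\setminus\{0\})=0$. For small $r$,
\[
\mu(E\cap B(0,r))\le\int_0^rx^{-1/4}\,dx=\tfrac43r^{3/4},\qquad
\mu(B(0,r))\ge\frac{c\,r^{1/2}}{\log(1/r)} .
\]
Thus $0\in O_E$, and $\cH(\partial^*E)=0$.

For small $\rho>0$, consider the curves $\gamma_t(x):=(x,tg(x))$, where
$|x|\le\rho$ and $1/3<t<2/3$. In the coordinates $(x,t)$ the measure $\mu$ has density
\[
w(\gamma_t(x))g(x)\ge\frac{c\,|x|^{-1/4}}{\log(1/|x|)}\ge M(\rho),
\]
where $M(\rho)\to\infty$ as $\rho\to0$. Let $u_i$ be locally Lipschitz with
$u_i\to\chi_E$ in $L^1(B(0,1),\mu)$. Then $u_i(\gamma_t(x))\to\chi_{\{x>0\}}$ in
$L^1(dx\,dt)$. Since $|\gamma_t'|\le2$,
\[
\liminf_{i\to\infty}\int_{B(0,1)}|\nabla u_i|\,d\mu
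\ge\frac{M(\rho)}2\liminf_{i\to\infty}\int_{1/3}^{2/3}\int_{-\rho}^{\rho}
|(u_i\circ\gamma_t)'|\,dx\,dt\ge\frac{M(\rho)}6 .
\]
Hence $P(E,B(0,1))=\infty$. Since $\bs E\subset\partial E$, Theorem
\ref{thm:main} shows that $0\in\bs E$ and $\cH(\{0\})=\infty$. So the
$\sigma$-finiteness assumption of that theorem cannot be waived even at one point.
\end{example}

\begin{remark}
It is asked in \cite[Section 5]{L} whether, for an arbitrary measurable set $E$
in a PI space, $1$-almost every curve that meets $I_E$ and $O_E$ must meet
$\partial^*E$. The answer is negative. Take $E$ and $\gamma_t$ as above, but use
the $A_1$ weight $|z|^{-3/2}$, which makes $\R^2$ a PI space. We still have
$0\in O_E$, so the curves $\gamma_t$ join $O_E$ to $I_E$ and avoid
$\partial^*E$. The density of $\mu$ in the coordinates $(x,t)$ is bounded from
below. So every nonnegative Borel function in $L^1(\mu)$ has a finite integral
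over almost every $\gamma_t$, and the family has positive $1$-modulus.
\end{remark}

We close with some comments on the sharpness of the results.

\begin{remark}
The factor $N(x,r)$ in Definition \ref{def:regular} has the right order of
growth. In $\R^n$ we have $N=1+n\log20$, while $rP(G,\R^n)\ge n|G|$ for all
$G\subset B(x,r)$. If $\Lambda N$ were replaced by $o(N)$, there would be no
regular sets for large $n$, and Theorem \ref{thm:main} would fail.

The inequality of Theorem \ref{thm:main} has no converse in general. Let
$X:=\{0\}\cup\{\pm2^{-k}:\,k\in\N\}$, with mass $2^{-k/2}$ at $\pm2^{-k}$, and
let $E:=X\cap(0,\infty)$. Then $P(E,X)=0$, but $\bs E=\partial^*E=\{0\}$ has
infinite $\cH$-measure.

The factor $L$ cannot be omitted from Theorem \ref{thm:PI}. Let $X\subset\R^2$
consist of two half-lines meeting at an acute angle, with the Euclidean
distance and the length measure, and let $E$ be one of them. Then $P(E,X)=1$
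but $\bo E=\emptyset$.
\end{remark}

\begin{example}
In \eqref{eq:halfballs} one cannot require the two half-balls to point in
opposite directions. Let $\Om$ be an open equilateral triangle, and let $E$ be
the union of the triangles removed at the odd stages of the construction of the
Sierpi\'nski gasket $K$. In all small balls centered on $K$, both $E$ and
$\Om\setminus E$ occupy a fixed proportion. So
$\partial^*E\cap\Om=K\cap\Om$ and $P(E,\Om)=\infty$. Suppose that
$x\in K\cap\Om$, and that $E$ or its complement asymptotically fills
$B_\nu^+(x,r_j)$ along a sequence $r_j\to0$. After rescaling, each compact
convex subset of the half-ball eventually misses $K$, and so it lies in a
single removed triangle. That triangle does not contain $x$, and it follows
that $\nu$ is one of the three inner normals of the removed triangles. No two
of these normals are opposite.
\end{example}

\begin{remark}\label{rmk:strong}
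The criterion fails for the intersection of $\bo E$ with the strong boundary of
\cite{L-new}. Kahane \cite{Ka} constructed measurable sets $E\subset\R$,
neither null nor of full measure, whose densities in two adjacent intervals of
length $r$ differ by an amount that tends to zero uniformly as $r\to0$; see
also \cite{NS}. Such a set has no jump points, so its perimeter is infinite. If
$E$ nearly fills a short interval, it also nearly fills the two neighboring
intervals. Hence at every point of $\bo E$ the complement of $E$ has lower
density zero, and $\bo E$ is disjoint from the strong boundary.
\end{remark}

\end{document}
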